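\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hh}{\mathfrak{h}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Cubulating ascending HNN extensions]{Nonattracting subgroups and cubulation of ascending HNN extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given an injective endomorphism $\phi$ of a finite rank free group whose mapping torus is hyperbolic, we show that the mapping torus is virtually special, and hence linear over $\Z$. This was known for automorphisms and for irreducible endomorphisms. We remove the nonattracting subgroup system of $\phi$ by a Dehn filling, and then use a pingpong argument to lift the cubulation of the filled group. The theorem also holds with any virtually torsion-free hyperbolic group in place of the free group.
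\end{abstract}

\maketitle

\section{Introduction}

Let $\F$ be a free group of finite rank and let $\phi:\F\to\F$ be an injective endomorphism. The group
\[ \F*_\phi=\langle \F,t \mid txt^{-1}=\phi(x),\ x\in \F\rangle \]
is called the \textit{mapping torus}, or the \textit{ascending HNN extension}, of $\phi$. These groups are coherent by Feighn--Handel \cite{FH} and residually finite by Borisov--Sapir \cite{BS}. Mutanguha \cite{Mu} showed that they are hyperbolic exactly when they contain no Baumslag--Solitar subgroup. Dru\c{t}u and Sapir \cite{DS} found examples which are not linear, but those examples are not hyperbolic.

It is natural to ask whether the hyperbolic ones are always cubulated, and therefore virtually special and linear. The subgroup $\F$ is distorted, so Wise's hierarchy theorem \cite{Wi} does not apply. The problem is a basic case of the question of combining special groups along non-quasiconvex subgroups, which is discussed in \cite[Question 1.4]{Mj}. Our main theorem answers it.

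\vspace{0.2cm}
\textbf{Theorem \ref{main}.} \textit{Let $\phi$ be an injective endomorphism of a finite rank free group $\F$. If $\F*_\phi$ is hyperbolic, then it is virtually special.}
\vspace{0.2cm}

It follows that a mapping torus with no Baumslag--Solitar subgroup is linear over $\Z$, and is virtually the mapping torus of a free group \textit{automorphism} (Corollary \ref{app}).

Two cases of the theorem are due to Hagen and Wise. They cubulated $\F*_\phi$ when $\phi$ is irreducible \cite{HW16}, and when $\phi$ is an automorphism \cite{HW15}. Dahmani, Krishna and Mutanguha \cite{DKM} extended the second result to automorphisms of arbitrary hyperbolic groups. We use all three results. As far as we know, endomorphisms which are neither irreducible nor surjective had not been dealt with. Our method also gives the endomorphism version of \cite{DKM}.

\vspace{0.2cm}
\textbf{Theorem \ref{relative}.} \textit{Let $\phi$ be an injective endomorphism of a virtually torsion-free hyperbolic group $H$. If $H*_\phi$ is hyperbolic, then it is virtually special.}
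\vspace{0.2cm}

The proof has some resemblance to the way Ghosh \cite{Gh}, building on the weak attraction theory of Handel and Mosher \cite{HM}, produces fully irreducible automorphisms. There the obstruction to irreducibility is a malnormal \textit{nonattracting subgroup system}. It is made trivial by pingpong, while finitely many leaf segments are protected from cancellation. The remaining obstruction is removed by asking whether the natural edges in a sequence of Stallings graphs have bounded length.

Similar ingredients appear here for a single endomorphism. The natural edges of the Stallings graphs of $\phi^k(\F)$ produce the nonattracting subgroup system. We make this system finite by a Dehn filling which protects finitely many turns. What remains is virtually assembled from irreducible train track maps. To return from the filled group to the original one we prove a converse to Wise's malnormal special quotient theorem.

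\vspace{0.2cm}
\textbf{Theorem \ref{ascent}.} \textit{Let $G$ be a torsion-free hyperbolic group and let $\{P_i\}$ be a finite malnormal family of quasiconvex, virtually special subgroups. If a single sufficiently long Dehn filling of $G$, with each $P_i/N_i$ finite or virtually cyclic, is virtually special, then so is $G$.}
\vspace{0.2cm}

Several of the techniques are borrowed. For free groups, Proposition \ref{immersion} is a weak form of the structure theorem of Mutanguha \cite{Mu}, which extends work of Reynolds \cite{Re}; the separation of long edges from short ones also comes from there. The retraction in Proposition \ref{qc} is modeled on Mitra's ladders \cite{Mi}. Proposition \ref{pingpong} is in the spirit of rotating families \cite{DGO}. Treating a reducible map by induction on its invariant free factors, with the help of the theorem of Groves and Manning \cite{GM23}, is the strategy of \cite{DKM}. Unlike that paper, we construct no walls in the mapping torus by hand.

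\section{Preliminaries}

This section fixes notation and states the results that we quote.

\subsection{Mapping tori}\label{tori}
The presentation of $H*_\phi$ makes sense for any endomorphism $\phi$ of a group $H$. We have $H*_\phi=\widehat H\rtimes\langle t\rangle$, where $\widehat H$ is the direct limit of $H\to H\to\cdots$ under $\phi$. The \textit{height} $\chi:H*_\phi\to\Z$ has kernel $\widehat H$ and $\chi(t)=1$. If $\phi$ is injective, then $\widehat H=\bigcup_{k\geq0}t^{-k}Ht^k$. The description as a direct limit gives the following facts.
\begin{enumerate}
\item $H*_{\phi^m}$ has index $m$ in $H*_\phi$.
\item If $\phi(A)\leq A$ and $\phi^k(H)\leq A\leq H$ for some $k$, then $A*_\phi=H*_\phi$.
\item If $\phi(A)\leq A$ and $A$ has finite index in $H$, then $A*_\phi$ is a finite index subgroup of $H*_\phi$.
\end{enumerate}
If $H$ is finitely generated, every finite index subgroup contains a subgroup $A$ as in (3). One takes the intersection of the kernels of all homomorphisms from $H$ to a suitable finite group.

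\begin{lemma}[\cite{BS}]\label{rf}
Mapping tori of injective endomorphisms of finite rank free groups are residually finite.
\end{lemma}

\begin{lemma}[\cite{Se}]\label{cohopf}
An injective endomorphism of a one-ended torsion-free hyperbolic group is surjective.
\end{lemma}

\subsection{Free splittings and train track maps}
A \textit{free splitting} of a finitely generated torsion-free group $H$ is a minimal simplicial $H$-tree, not a point, with trivial edge stabilizers. Its vertex stabilizers are proper free factors, so they have smaller rank than $H$ by Grushko's theorem. A \textit{Grushko tree} is a free splitting whose nontrivial vertex stabilizers are one-ended.

A \textit{natural vertex} is a vertex of valence at least three, and a \textit{natural edge} is a segment between consecutive natural vertices. The number of orbits of natural edges is bounded in terms of the rank of $H$. A \textit{germ} at a vertex is an oriented edge starting there, and a \textit{turn} is a pair of germs at one vertex.

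A map $f$ of an $H$-tree is \textit{$\phi$-equivariant} if $f(xp)=\phi(x)f(p)$. If $f$ sends edges to edge paths, its \textit{transition matrix} $M$ records the number $M_{e,e'}$ of times that $f(e)$ crosses the orbit of $e'$. A self-map $h$ of a graph, sending vertices to vertices, is a \textit{train track map} if every iterate of $h$ is an immersion on every edge.

\subsection{Virtually special groups}
A group is \textit{virtually special} if a finite index subgroup is the fundamental group of a compact special cube complex. A hyperbolic group acting properly and cocompactly on a CAT(0) cube complex is virtually special \cite{Ag13}. A virtually special hyperbolic group is linear over $\Z$, and its quasiconvex subgroups are separable, virtually special, and virtual retracts \cite{HaW}.

\begin{lemma}\label{hierarchy}
Suppose a hyperbolic group $G$ is a finite graph of groups with trivial or infinite cyclic edge groups. Then the vertex groups are quasiconvex \cite[Proposition 1.2]{Bo98}. If they are virtually special, then so is $G$ \cite[Theorem 13.3]{Wi}.
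\end{lemma}

\begin{lemma}[\cite{GM23}, Theorems A and D]\label{GM}
Suppose a hyperbolic group $G$ acts cocompactly on a CAT(0) cube complex with quasiconvex hyperplane stabilizers. Then the cell stabilizers are quasiconvex. If they are virtually special, then so is $G$.
\end{lemma}

\begin{lemma}[\cite{HW15}, \cite{DKM}]\label{auto}
If $\phi$ is an automorphism of a hyperbolic group $H$ and $H*_\phi$ is hyperbolic, then $H*_\phi$ is virtually special.
\end{lemma}

\begin{lemma}[\cite{HW16}, \cite{DKL}]\label{irred}
Let $h$ be a train track map of a finite connected graph whose transition matrix is irreducible with Perron--Frobenius eigenvalue greater than $1$. If the fundamental group of its mapping torus is hyperbolic, then it is virtually special.
\end{lemma}

Hagen and Wise cubulate this group when $h$ is $\pi_1$-injective. By \cite[Theorem 1.1]{DKL}, the injective endomorphism which $h_*$ induces on $\pi_1/\bigcup_k\ker h_*^k$ is again represented by an expanding irreducible train track map. It has the same mapping torus group, so injectivity need not be assumed.

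\subsection{Dehn filling}
Let $G$ be hyperbolic and let $\{P_i\}$ be a finite, almost malnormal family of quasiconvex subgroups. Then $G$ is hyperbolic relative to $\{P_i\}$ \cite{Bo12}. Given normal subgroups $N_i\lhd P_i$, let $K$ be their normal closure in $G$. The quotient $\pi:G\to\overline G=G/K$ is a \textit{Dehn filling}. A statement holds for \textit{sufficiently long} fillings if it holds whenever the $N_i$ avoid a certain finite subset of $G\setminus\{1\}$.

Let $X$ be the cusped space of \cite{GM08}, obtained by attaching a combinatorial horoball to each coset $\gamma P_i$ in a Cayley graph. It is a locally finite hyperbolic graph. Its vertices of depth zero are the elements of $G$, and $G$ acts freely on the vertices with finitely many orbits at each depth.

\begin{lemma}\label{filling}
There is $\delta$ such that $X$ is $\delta$-hyperbolic and the following hold for all sufficiently long fillings.
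\begin{enumerate}
\item The groups $P_i/N_i$ embed in $\overline G$, and $\overline G$ is hyperbolic relative to them \cite{Os,GM08}.
\item $K$ is a free product of conjugates of the $N_i$ \cite[Theorem 7.19]{DGO}.
\item $\overline X=K\backslash X$, which up to loops and multiple edges is the cusped space of $\overline G$, is $\delta$-hyperbolic \cite[Proposition 2.3]{AGM}.
\end{enumerate}
Moreover, $K$ misses any given finite subset of $G\setminus\{1\}$ if the filling is sufficiently long \cite{Os}.
\end{lemma}

If the groups $P_i/N_i$ in (1) are finite or virtually cyclic, then $\overline G$ is hyperbolic, and they form an almost malnormal quasiconvex family in it.

\begin{lemma}[Malnormal special quotient theorem, \cite{Wi}]\label{msqt}
If $G$ is virtually special, there are finite index subgroups $\dot P_i\lhd P_i$ such that $\overline G$ is hyperbolic and virtually special whenever each $N_i$ has finite index in $\dot P_i$.
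\end{lemma}

\begin{lemma}[\cite{Hr}, Theorems 1.4 and 9.1]\label{hruska}
Let $W\leq G$ be relatively quasiconvex: the depth zero vertices of geodesics of $X$ with endpoints in $W$ lie at bounded distance from $W$. If every infinite intersection $W\cap\gamma P_i\gamma^{-1}$ has finite index in $\gamma P_i\gamma^{-1}$, then $W$ is finitely generated and undistorted, and hence quasiconvex in $G$.
\end{lemma}

\section{Stallings graphs, the limit tree and nonattracting subgroups}\label{sec:tree}

\textbf{Standing assumptions for this section:}
\begin{enumerate}
\item $H$ is a torsion-free hyperbolic group, and $\phi:H\to H$ is injective but not surjective.
\item $G=H*_\phi$ is hyperbolic.
\item No $\phi^m(H)$ is contained in a proper free factor of $H$.
\end{enumerate}
By (2) the group $H$ is not cyclic, and by Lemma \ref{cohopf} it is not one-ended. So it has a Grushko tree $T$, whose edges we give length one.

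\subsection{Stallings graphs}
Let $T_k\subset T$ be the minimal subtree of $\phi^k(H)$, which exists by (3). We let $H$ act on $T_k$ through $\phi^k$. Then $T_k$ is a free splitting of $H$, and the inclusion $T_{k+1}\subset T_k$ is $\phi$-equivariant. The finite graph $\Gamma_k=H\backslash T_k$ is the \textit{Stallings graph} of $\phi^k(H)$.

\begin{lemma}\label{uniform}
There is $k_0$ such that the trees $T_k$, $k\geq k_0$, have the same elliptic subgroups. For these $k$ there are $H$-equivariant quasi-isometries $T_k\to T_{k+1}$ with constants independent of $k$.
\end{lemma}

\begin{proof}
One-ended groups are elliptic in $T$, so $\phi$ takes elliptic subgroups of $T$ to elliptic subgroups. The free factor systems of the $T_k$ therefore increase with $k$, and so they stabilize at some $k_0$.

There are then equivariant maps between $T_{k_0}$ and $T_{k_0+1}$ in both directions, and by cocompactness they are quasi-isometries. Let $u:T_{k_0}\to T_{k_0+1}$ be one of them. For $k\geq k_0$ it takes the axis of $\phi^k(x)$ to within uniform Hausdorff distance of the axis of $\phi^{k+1}(x)$. Each minimal subtree is the union of its axes. So $u|T_k$, followed by nearest point projection to $T_{k+1}$, is the required map.
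\end{proof}

\begin{lemma}\label{unbounded}
The lengths of the natural edges of the trees $T_k$ are unbounded.
\end{lemma}

\begin{proof}
Suppose not. Then the graphs $\Gamma_k$ have bounded size. Each map $\Gamma_{k+1}\to\Gamma_k$ is onto, since otherwise $\phi(H)$ would be elliptic in the free splitting dual to an omitted edge, contrary to (3). So this map is an isomorphism of graphs for some $k\geq k_0$.

The trees $T_k$ and $T_{k+1}$ have the same nontrivial vertex stabilizers. It follows that $\phi$ maps each of these into another one, and that it induces a permutation of their conjugacy classes. Let $A$ be one of them. For some $m\geq k_0$, a composition $\psi$ of $\phi^m$ with an inner automorphism satisfies $\psi(A)\leq A$.

Since $m\geq k_0$, the group $\psi(A)$ lies in a one-ended vertex group $B$ of $T$. The group $B$ is elliptic in $T_k$ and meets $A$ nontrivially, so $B\leq A$. Lemma \ref{cohopf} gives $\psi(B)=B$, and injectivity gives $A=B=\psi(A)$. Hence $\phi$ maps each vertex stabilizer of $T_{k+1}$ \textit{onto} the stabilizer of the same vertex in $T_k$.

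Consequently $T_{k+1}$ contains every edge of $T_k$ at each of its vertices, so $T_{k+1}=T_k$. Now $\phi(H)$ and $H$ act freely on the edges of $T_k$ with the same orbits. Thus $\phi(H)=H$, a contradiction.
\end{proof}

\begin{proposition}\label{immersion}
There is a free splitting $S$ of $H$, with an invariant metric, and an injective $\phi$-equivariant map $f:S\to S$ such that:
\begin{enumerate}
\item $f$ takes vertices to vertices and has an irreducible transition matrix $M$;
\item $f$ multiplies distances by the Perron--Frobenius eigenvalue $\lambda\geq1$ of $M$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textit{Step 1: Long natural edges persist.}
Let $k\geq k_0$, and identify the ends of $T_k$ and $T_{k+1}$ by Lemma \ref{uniform}. A natural edge $e$ of either tree partitions the ends into two sets, whose convex hulls are at distance $|e|$. If $|e|$ is large, the hulls of the same two sets in the other tree are disjoint and at a comparable distance. The bridge between them has no branching in its interior, because a branch would contain an end belonging to neither set. So the bridge is a natural edge.

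Thus there are $L>1$ and $D>0$, independent of $k$, with the following property. A natural edge of length $\ell\geq D$ in one of $T_k,T_{k+1}$ defines the same partition as a natural edge of length at least $\ell/L$ in the other.

\textit{Step 2: Collapsing the short edges.}
Let $n$ bound the number of orbits of natural edges. By Lemma \ref{unbounded}, some $T_k$ with $k\geq k_0$ has a natural edge longer than $L^{2n+2}D$. For some $0\leq i\leq n$, no natural edge of $T_k$ has length in $(L^{2i}D,L^{2i+2}D]$. Call a natural edge of $T_k$ or $T_{k+1}$ \textit{long} if its length exceeds $L^{2i+1}D$, and \textit{short} otherwise.

By Step 1 the long edges of the two trees define the same partitions. Collapsing the short edges therefore gives the same free splitting $S'$ from both trees. A short edge of $T_{k+1}$ contains no long edge of $T_k$. Hence the inclusion $T_{k+1}\subset T_k$ descends to a $\phi$-equivariant map $f':S'\to S'$. It takes vertices to vertices and maps each segment monotonically onto a segment, possibly a point.

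\textit{Step 3: Passing to a top stratum.}
Draw an arrow between edge orbits $e\to e'$ when $f'(e)$ crosses $e'$. Choose a strongly connected component which receives no arrow from outside, and collapse all other edges. We get a free splitting $S$ and an induced map $f$, still monotone on segments. If the transition matrix of $f$ were zero, then $f$ would be constant and $\phi(H)$ would be elliptic, contrary to (3). So the matrix is irreducible and no edge is collapsed. Give the edges the lengths prescribed by a positive eigenvector, and make $f$ linear on edges. Then $f$ is injective and multiplies distances by $\lambda$.
\end{proof}

\subsection{The limit tree}
Let $\widehat S$ be the direct limit of $S\to S\to\cdots$ under $f$. It is an $\mathbb R$-tree containing $S$. The group $G$ acts on it, with $t$ acting on $S$ as $f$, and $\widehat S=\bigcup_{k\geq 0}t^{-k}S$. An element $\gamma$ multiplies distances by $\lambda^{\chi(\gamma)}$. Since $S$ has trivial edge stabilizers, $\widehat H$ acts freely on the set of directions at points of $\widehat S$.

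By a \textit{vertex} of $\widehat S$ we mean a $G$-translate of a vertex of $S$. A vertex of $S$ is \textit{periodic} if its $H$-orbit is periodic under $f$. Every vertex of $\widehat S$ is a translate of a periodic one. We write $H_v$ and $P_v$ for the stabilizers of $v$ in $H$ and in $G$.

\begin{lemma}\label{stab}
If $v$ is periodic, then $P_v$ is the mapping torus of an injective endomorphism of $H_v$.
\end{lemma}

\begin{proof}
Let $m$ be the period, and choose $x\in H$ so that $s=xt^m$ fixes $v$. Then $sH_vs^{-1}\leq H_v$. The height of any element of $P_v$ is a multiple of $m$. If $y\in P_v\cap\widehat H$, then $s^kys^{-k}\in H\cap P_v=H_v$ for large $k$. So $P_v=\big(\bigcup_k s^{-k}H_vs^k\big)\rtimes\langle s\rangle$.
\end{proof}

If $\lambda=1$, then $f$ takes edges to edges and $\widehat S$ is a simplicial $G$-tree with finite quotient. The height is injective on its edge stabilizers. After subdividing inverted edges we obtain:

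\begin{lemma}\label{lambdaone}
If $\lambda=1$, then $G$ is a finite graph of groups whose edge groups are cyclic and whose vertex groups are cyclic or of the form $P_v$.
\end{lemma}

\subsection{The nonattracting subgroups}
Suppose now that $\lambda>1$. If $x\in H$ is not elliptic in $S$, then the axis of $\phi^k(x)$ contains $f^k(e)$ for some edge $e$. So the vertex groups of $S$ carry exactly the conjugacy classes which are not attracted to the lamination of $f$. They form the nonattracting subgroup system, and the groups $P_v$ are their mapping tori. Fix periodic representatives $v_1,\dots,v_r$ of the $G$-orbits of vertices, and put $P_i=P_{v_i}$.

\begin{proposition}\label{qc}
If $\lambda>1$, then $\{P_1,\dots,P_r\}$ is a malnormal family of quasiconvex subgroups of $G$.
\end{proposition}

\begin{proof}
An element fixing two points of $\widehat S$ has height zero because $\lambda>1$. It then fixes a direction, and so is trivial. This proves malnormality.

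Fix a periodic vertex $v$. We build a coarse retraction of $G$ onto $P_v$. Choose a point $o\in S$ which is not a vertex of $\widehat S$. Choose representatives $\epsilon_1,\dots,\epsilon_q$ for the $H$-orbits of germs at periodic vertices. Each such germ $\epsilon$ equals $x(\epsilon)\epsilon_j$ for a unique $j$ and a unique $x(\epsilon)\in H$.

Given $\gamma\in G$, put $y=\gamma^{-1}v$, and let $k\geq0$ be least such that $t^ky$ is a periodic vertex of $S$. Let $\epsilon$ be the germ at $t^ky$ pointing to $t^ko$. Define
\[ \varrho(\gamma)=\gamma\,t^{-k}x(\epsilon). \]
Then $\varrho(p\gamma)=p\varrho(\gamma)$ for $p\in P_v$. The point $\varrho(\gamma)^{-1}v$ is the origin of some $\epsilon_j$, so $\varrho(G)$ lies at bounded distance from $P_v$. To show that $P_v$ is undistorted, it remains to show that $\varrho(\gamma)^{-1}\varrho(\gamma a)$ takes finitely many values, where $a$ is $t$ or one of finitely many generators of $H$.

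Let $\epsilon'$ be the germ at $t^ky$ pointing to $t^kao$. Substituting in the definition gives
\[ \varrho(\gamma a)=\gamma\,t^{-k}x(\epsilon'), \]
except when $a=t$ and $t^{-1}y$ is itself a periodic vertex of $S$. In that case $k=0$ and $\varrho(\gamma t)=\gamma\,x(\epsilon')\,x(f\epsilon_j)^{-1}t$ for some $j$. The element $x(\epsilon)^{-1}x(\epsilon')$ depends only on the $H$-orbit of $(\epsilon,\epsilon')$, and it is trivial if $\epsilon=\epsilon'$. So it is enough to prove the following.

\textit{Claim:} the pairs $(\epsilon,\epsilon')$ with $\epsilon\neq\epsilon'$ lie in finitely many $H$-orbits.

\textit{Proof of claim:} If $\epsilon\ne\epsilon'$, then $y$ lies in the segment $J=[o,ao]\subset S$, and $(\epsilon,\epsilon')$ is the turn of $f^k(J)$ at $f^k(y)$. Let $l\leq k$ be least such that $f^l(y)$ is a vertex of $S$. The turn of $f^l(J)$ at that vertex is a turn of $J$ if $l=0$. Otherwise it is a turn in the image of a single edge. In either case it lies in one of finitely many orbits. Finally, $k-l$ is at most the number of $H$-orbits of vertices.
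\end{proof}

\section{Pingpong argument for Dehn fillings}

\textbf{Standing assumptions for this section:} $G$ is any torsion-free hyperbolic group, $\{P_i\}$ is a finite malnormal family of quasiconvex subgroups, and $\pi:G\to\overline G=G/K$ is a Dehn filling.

The full preimage of a quasiconvex subgroup of $\overline G$ is usually not finitely generated. The next proposition says that it is nevertheless exhausted by quasiconvex subgroups. The required length of the filling does not depend on the subgroup, and this is what we need.

\begin{proposition}\label{pingpong}
The following holds for all sufficiently long fillings in which each $N_i$ has finite index in $P_i$. If $\overline W\leq\overline G$ is quasiconvex and $\Sigma\subset\pi^{-1}(\overline W)$ is finite, then there is a quasiconvex subgroup $W$ of $G$ with $\Sigma\subset W\leq\pi^{-1}(\overline W)$.
\end{proposition}

\begin{proof}
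\textit{Step 1: Constants.}
Let $\delta$ be as in Lemma \ref{filling}, and let $q:X\to\overline X$ be the quotient map. It preserves depth. Horoballs in $\overline X$ are quasiconvex with a constant depending only on $\delta$ \cite[Lemma 3.26]{GM08}. So there is an integer $\sigma=\sigma(\delta)$ such that the union of a $2\delta$-quasiconvex subset of $\overline X$ with any collection of horoballs meeting it is $\sigma$-quasiconvex.

By the local-to-global principle, there is $R=R(\delta)$ such that a path in $X$ whose subpaths of length at most $R-2\sigma$ are $(1,4\sigma)$-quasigeodesics is a uniform quasigeodesic.

The elements of $G$ which move some vertex of depth at most $R$ by at most $4(R+\sigma)$ lie in finitely many conjugacy classes. We take the filling so long that $K$ contains none of them except the identity. Then $q$ maps the ball of radius $R+\sigma$ about any vertex of depth at most $R$ isometrically onto the corresponding ball of $\overline X$. This is the last condition on the filling.

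\textit{Step 2: A saturated hull.}
Join $1$ to each element of $\Sigma$ by a path in the Cayley graph. Let $\overline D\subset\overline G$ consist of $\overline W$ and the $\overline W$-translates of the projected vertices of these paths. Let $\overline Y_0$ be the union of all geodesics of $\overline X$ with endpoints in $\overline D$. It is $2\delta$-quasiconvex. Let $\overline Y$ be the union of $\overline Y_0$ and all horoballs which it meets at positive depth. Then $\overline Y$ is $\overline W$-invariant and $\sigma$-quasiconvex, and it contains every horoball which it meets at positive depth.

The groups $P_i/N_i$ are finite. So geodesics between points of $\overline G$ have bounded depth, and $\overline G$ is quasi-isometrically embedded in $\overline X$. Since $\overline W$ is quasiconvex, $\overline Y_0$ lies at bounded distance from $\overline W$. Each horoball has finitely many vertices at each depth. It follows that $\overline W$ has finitely many orbits of vertices of each depth in any bounded neighborhood of $\overline Y$.

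\textit{Step 3: Lifting the hull.}
Let $Y=q^{-1}(\overline Y)$. Let $Z$ be the subgraph of $X$ spanned by the vertices within $\sigma$ of $Y$, and let $Z_0$ be the component of $Z$ containing $1$.

Suppose $y,y'$ are vertices of $Y$ with $d(y,y')\leq R$. We claim that a geodesic $[y,y']$ lies in $Z$. If $y$ has depth at most $R$, this follows from Step 1 and the $\sigma$-quasiconvexity of $\overline Y$. If $y$ has depth greater than $R$, the geodesic stays in the horoball containing $y$, and that horoball lies in $Y$.

Consequently, vertices $z,z'\in Z$ with $d(z,z')\leq R-2\sigma$ are joined in $Z$ by a path of length at most $d(z,z')+4\sigma$. By the choice of $R$, the geodesics of the graph $Z_0$ are uniform quasigeodesics of $X$. So $Z_0$ is quasiconvex in $X$.

\textit{Step 4: The stabilizer.}
Let $W$ be the stabilizer of $Z_0$ in $\pi^{-1}(\overline W)$. The paths chosen in Step 2 lie in $Y$, so $\Sigma\subset W$. An element of $\pi^{-1}(\overline W)$ which moves one vertex of $Z_0$ to another lies in $W$. By Step 2, therefore, $W$ has finitely many orbits of vertices of each depth in $Z_0$. Together with Step 3, this shows that $W$ is relatively quasiconvex.

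Suppose $W\cap\gamma P_i\gamma^{-1}$ is infinite. Geodesics between its elements go arbitrarily deep into the horoball on $\gamma P_i$, and so $Z_0$ meets this horoball at depth greater than $\sigma$. The horoball then lies in $Y$, and hence in $Z_0$. The group $\gamma N_i\gamma^{-1}\leq K$ preserves the horoball, so it lies in $W$. By Lemma \ref{hruska}, $W$ is quasiconvex in $G$.
\end{proof}

\begin{theorem}\label{ascent}
Suppose that each $P_i$ is virtually special. There is a finite set $B\subset G\setminus\{1\}$ with the following property. If, for some $N_i\lhd P_i$ disjoint from $B$, each $P_i/N_i$ is finite or virtually cyclic and $\overline G$ is virtually special, then $G$ is virtually special.
\end{theorem}

\begin{proof}
Choose $B$ so that Lemma \ref{filling} and Proposition \ref{pingpong} apply to fillings avoiding $B$.

\textit{Step 1: Reduction to finite index kernels.}
The groups $P_i/N_i$ are residually finite and form an almost malnormal quasiconvex family in $\overline G$. By Lemma \ref{msqt} we can fill $\overline G$ along finite index subgroups of them which miss the image of $B$, obtaining a virtually special group. This group is a filling of $G$ avoiding $B$. So we may assume that each $N_i$ has finite index in $P_i$.

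Let $\overline G_0\leq\overline G$ be a finite index subgroup acting freely and cocompactly on a CAT(0) cube complex $\overline C$. Put $G_0=\pi^{-1}(\overline G_0)$. The hyperplane stabilizers in $\overline G_0$ are quasiconvex.

\textit{Step 2: Walls for $G_0$.}
Let $\Xi$ be a simply connected simplicial $2$-complex on which $G_0$ acts freely and cocompactly. Choose an equivariant map from its vertices to the vertices of $\overline C$. For a hyperplane $\hh$ of $\overline C$, let $E_\hh$ be the set of edges of $\Xi$ whose endpoints map to opposite sides of $\hh$. Every triangle contains zero or two edges of $E_\hh$. A \textit{track} of $\hh$ is a class for the equivalence relation on $E_\hh$ generated by lying in a common triangle; compare \cite{Du}.

Each edge lies in finitely many of the sets $E_\hh$. So there are finitely many $G_0$-orbits of pairs $(\hh,e)$ with $e\in E_\hh$. Hence there are finitely many orbits of pairs $(\hh,\tau)$ with $\tau$ a track of $\hh$. Let $(\hh_j,\tau_j)$ represent them. The stabilizer $U_j$ of $(\hh_j,\tau_j)$ acts on $\tau_j$ with finitely many orbits, and it is finitely generated because $\tau_j$ is connected. By Proposition \ref{pingpong} there is a quasiconvex subgroup $W_j$ with
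\[ U_j\leq W_j\leq \mathrm{Stab}_{G_0}(\hh_j). \]

The set $W_j\tau_j$ is a union of tracks of $\hh_j$, so it is a mod $2$ cocycle. As $\Xi$ is simply connected, it is the coboundary of a partition of the vertices into two sets. We call the translates of these partitions \textit{walls}, and index them by the cosets $\gamma W_j$. We say that the wall $\gamma W_j$ \textit{belongs to} the hyperplane $\gamma\hh_j$.

For each $\hh$, the coboundaries of the walls belonging to $\hh$ partition $E_\hh$. An edge path between vertices whose images are separated by $\hh$ crosses $E_\hh$ an odd number of times. So it crosses some wall belonging to $\hh$ an odd number of times. Thus:

\smallskip
$(*)$ \textit{the number of walls separating two vertices of $\Xi$ is at least the distance between their images in $\overline C$.}
\smallskip

\textit{Step 3: The cube complex.}
Each edge of $\Xi$ is crossed by boundedly many walls. Discard the walls having a side at bounded distance from their coboundary. Only boundedly many of these separate any two vertices. The stabilizer of each remaining wall is commensurable with a conjugate of some $W_j$, so it is quasiconvex. Sageev's construction \cite{Sa95,Sa97} now gives a cocompact action of $G_0$ on a CAT(0) cube complex $C$ with quasiconvex hyperplane stabilizers.

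Let $V$ be the stabilizer of a cell of $C$. It is quasiconvex by Lemma \ref{GM}. The number of walls separating a given vertex of $\Xi$ from its $V$-translates is bounded. By $(*)$, the group $\pi(V)$ has a bounded orbit in $\overline C$. So $\pi(V)$ is finite, and it is trivial because $\overline G_0$ acts freely. That is, $V\leq K$.

By Lemma \ref{filling}(2) and the Kurosh theorem, $V$ is a free product of a free group and finitely many subgroups of conjugates of the $P_i$. Each factor is a retract of $V$, so it is quasiconvex in $G$. Hence each factor is virtually special, and so is $V$ by Lemma \ref{hierarchy}. Lemma \ref{GM} shows that $G_0$ is virtually special.
\end{proof}

\section{Proof of main theorem}\label{sec:main}

We first describe the fillings that we use. Keep the standing assumptions and notation of Section \ref{sec:tree}, and suppose that $\lambda>1$. For finite index normal subgroups $P_i^\circ\lhd P_i$, put
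\begin{equation}\label{kernels}
N_i=P_i^\circ\cap\widehat H .
\end{equation}
Then $P_i/N_i$ is virtually cyclic. For a vertex $w=\gamma v_i$ of $\widehat S$, put $N_w=\gamma N_i\gamma^{-1}$.

\begin{lemma}\label{quotient}
The filling $\overline G$ is the mapping torus of an endomorphism $\overline\phi$ of a finitely generated virtually free quotient $\overline H$ of $H$. The group $\overline H$ acts on a quotient tree $\overline S$ of $S$, with trivial edge stabilizers and finite vertex stabilizers $H_w/(H\cap N_w)$. The map $f$ descends to a $\overline\phi$-equivariant map $\overline f:\overline S\to\overline S$.

If the filling is sufficiently long, then every iterate of $\overline f$ is an immersion on every edge, and $\overline f$ has transition matrix $M$.
\end{lemma}

\begin{proof}
Let $L\lhd H$ be generated by the groups $H\cap N_w$, where $w$ ranges over the vertices of $S$. Each of these has finite index in $H_w$. Since $tN_wt^{-1}=N_{tw}$, we have $\phi(L)\leq L$. Every element of every $N_w$ is conjugate into $L$ by a power of $t$, so $K$ is the normal closure of $L$. Therefore $\overline G=\overline H*_{\overline\phi}$ with $\overline H=H/L$.

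The group $\overline H$ is obtained from the graph of groups $H\backslash S$ by replacing each vertex group $H_w$ with $H_w/(H\cap N_w)$. Its Bass--Serre tree is $\overline S=L\backslash S$. This proves the first part.

Let $(\epsilon,\epsilon')$ be a turn, at a vertex $w$, in the $f$-image of an edge. Since $\widehat H$ acts freely on directions, at most one element of $\widehat H$ takes the direction of $\epsilon$ to that of $\epsilon'$. If this element exists, it is nontrivial and fixes $w$. There are finitely many $H$-orbits of such turns. So for a sufficiently long filling, none of these elements lies in the corresponding $N_w$.

Suppose that the germs $f^k\epsilon$ and $f^k\epsilon'$ become equal in $\overline S$ for some $k\geq0$. Then some $n\in N_{t^kw}$ takes one to the other. So $t^{-k}nt^k\in N_w$ takes the direction of $\epsilon$ to that of $\epsilon'$, which we have excluded. Every turn in $f^m(e)$ has the form $(f^k\epsilon,f^k\epsilon')$. Hence $f^m(e)$ projects to a path without backtracking.
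\end{proof}

Note that $\overline\phi$ need not be injective, and that $\overline f$ may fold turns which no $f^m(e)$ takes. Neither matters in what follows.

\begin{theorem}\label{main}
Let $\phi$ be an injective endomorphism of a finite rank free group $\F$. If $G=\F*_\phi$ is hyperbolic, then it is virtually special.
\end{theorem}

\begin{proof}
We induct on the rank of $\F$. If $\phi$ is surjective, we apply Lemma \ref{auto}. If $\phi^m(\F)$ lies in a proper free factor $A$, then $A*_{\phi^m}$ has finite index in $G$ by Section \ref{tori}, and we apply the inductive hypothesis. So we may suppose that $H=\F$ satisfies the standing assumptions of Section \ref{sec:tree}. Take $S$, $f$ and $\lambda$ from Proposition \ref{immersion}.

By Lemma \ref{stab} and induction, every $P_v$ which is hyperbolic is virtually special. If $\lambda=1$, the theorem follows from Lemmas \ref{lambdaone} and \ref{hierarchy}. So assume $\lambda>1$. By Proposition \ref{qc}, the $P_i$ form a malnormal family of quasiconvex, virtually special subgroups.

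By Lemma \ref{rf}, there is a homomorphism $\rho$ from $G$ to a finite group whose kernel misses any prescribed finite set of nontrivial elements. Put $P_i^\circ=P_i\cap\ker\rho$ in \eqref{kernels}. We choose $\rho$ so that the filling is long enough for Lemma \ref{filling}, Theorem \ref{ascent} and Lemma \ref{quotient}. Then $\overline G$ is hyperbolic, and it is enough to show that $\overline G$ is virtually special.

The map $\rho$ factors through $\overline G$. Let $F'$ be its kernel on $\overline H$, and let $\Delta=\rho(\F)=\overline H/F'$. Conjugation by $\rho(t)$ maps the finite group $\Delta$ injectively into itself, so it is an automorphism $\theta$ of $\Delta$. In particular $\overline\phi(F')\leq F'$.

Since $H\cap N_w=H_w\cap\ker\rho$, the group $F'$ acts freely on $\overline S$. So $\Theta=F'\backslash\overline S$ is a finite graph, and $\overline f$ induces a train track map $h:\Theta\to\Theta$. The fundamental group of the mapping torus of $h$ is $F'*_{\overline\phi}$, which has finite index in $\overline G$.

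\textit{Claim:} the transition matrix $M'$ of $h$ is a direct sum of irreducible matrices, each with Perron--Frobenius eigenvalue $\lambda$.

Granting this, replace $h$ by a power for which all the blocks are primitive. The edges of each block form an $h$-invariant subgraph $\Theta_j$. It is connected, because the image of any one of its edges under a high iterate of $h$ covers it. Distinct subgraphs $\Theta_j$ meet only in vertices.

The mapping torus of $h$ is obtained by gluing the mapping tori of the maps $h|\Theta_j$ to the mapping torus of $h$ on the vertex set. Each component of the mapping torus of a self-map of a finite set is homotopy equivalent to a circle. These circles have nonzero height, so they are $\pi_1$-injective in each piece. Thus a finite index subgroup of $\overline G$ is a finite graph of groups with infinite cyclic edge groups. Its vertex groups are cyclic, or are the fundamental groups of the mapping tori of the $h|\Theta_j$.

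The vertex groups are quasiconvex by Lemma \ref{hierarchy}, and so they are hyperbolic. They are virtually special by Lemma \ref{irred}. Lemma \ref{hierarchy} now shows that $\overline G$ is virtually special, and Theorem \ref{ascent} shows that $G$ is.

\textit{Proof of claim:} The group $\Delta$ acts freely on the edges of $\Theta$, and $h(dp)=\theta(d)h(p)$ for $d\in\Delta$. Let $a,b$ be edges of $\Theta$ lying over edge orbits $e,e'$ of $S$. Then $\sum_{d\in\Delta}M'_{a,db}=M_{e,e'}$. Because $\theta$ is a bijection, we also have
\[ \sum_{d\in\Delta}M'_{da,b}=\sum_{d\in\Delta}M'_{a,\theta(d)^{-1}b}=M_{e,e'}. \]
So the left and right Perron--Frobenius eigenvectors of $M$ lift to positive left and right eigenvectors $\alpha,\beta$ of $M'$, with eigenvalue $\lambda$.

Let $J$ be a set of edges such that $M'_{a,b}=0$ whenever $a\in J$ and $b\notin J$. Then
\[ \sum_{a}\sum_{b\in J}\alpha_aM'_{a,b}\beta_b=\lambda\sum_{b\in J}\alpha_b\beta_b=\sum_{a\in J}\sum_{b\in J}\alpha_aM'_{a,b}\beta_b . \]
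Hence $M'_{a,b}=0$ also when $a\notin J$ and $b\in J$. So $M'$ is a direct sum of irreducible blocks. Each block has a positive eigenvector with eigenvalue $\lambda$.
\end{proof}

\section{APPLICATIONS}

Mutanguha \cite{Mu} proved that the following are equivalent for an injective $\phi$:
\begin{itemize}
\item $\F*_\phi$ is hyperbolic;
\item $\F*_\phi$ has no Baumslag--Solitar subgroup;
\item there are no $x\neq1$ and $k,m\geq1$ such that $\phi^k(x)$ is conjugate to $x^m$ in $\F$.
\end{itemize}
So the hypothesis of the main theorem can be stated algebraically.

\begin{corollary}\label{app}
Let $\phi$ be an injective endomorphism of a nontrivial finite rank free group $\F$, and suppose that $G=\F*_\phi$ has no Baumslag--Solitar subgroup. Then:
\begin{enumerate}
\item $G$ is linear over $\Z$, and its quasiconvex subgroups are separable;
\item a finite index subgroup of $G$ maps onto a nonabelian free group;
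\item a finite index subgroup of $G$ is the mapping torus of an automorphism of a finite rank free group.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem \ref{main}, $G$ is hyperbolic and virtually special. This gives (1). The group $G$ is not elementary, so it has a quasiconvex free subgroup of rank two. That subgroup is a virtual retract, which gives (2).

For (3), $G$ is virtually RFRS \cite{Ag08} and its first $\ell^2$-Betti number vanishes \cite{Lu}. By Kielak's theorem \cite{Ki}, a finite index subgroup maps onto $\Z$ with finitely generated kernel. The kernel is finitely presented by \cite{FH}. It is then free by \cite{Bi}, since $G$ has cohomological dimension two.
\end{proof}

\textbf{Example:} Let $\alpha$ be an automorphism of $A=\langle a,b,c\rangle$ with no nontrivial periodic conjugacy class. Extend it to $\F=A*\langle d\rangle$ by
\[ \phi|A=\alpha,\qquad \phi(d)=dad. \]
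The map $\phi$ doubles the number of letters $d^{\pm1}$ in a reduced word. So it is injective, not surjective, and reducible. Here $S$ is the Bass--Serre tree with vertex group $A$, we have $\lambda=2$, and the nonattracting subgroup system is $\{[A]\}$.

Suppose that $\phi^k(x)$ is conjugate to $x^m$ for some $x\neq1$. By the choice of $\alpha$, the element $x$ is not conjugate into $A$. All the iterates $\phi^{jk}(x)$ are conjugate to powers of $x$. So only finitely many elements of $A$ occur between consecutive letters $d^{\pm1}$ in their cyclic words. But $\phi^n(d)$ contains $d\,\alpha^i(a)\,d$ for all $0\leq i<n$, and the elements $\alpha^i(a)$ are distinct. This is a contradiction. So $\F*_\phi$ is hyperbolic, and Corollary \ref{app} applies to it.

\section{Relativized version of main theorem}

Section \ref{sec:tree} was written for free products of one-ended hyperbolic groups and a free group. We can therefore work relative to the one-ended factors. The filling makes these factors finite, and the main theorem then takes the place of Lemma \ref{irred}.

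\begin{theorem}\label{relative}
Let $\phi$ be an injective endomorphism of a virtually torsion-free hyperbolic group $H$. If $G=H*_\phi$ is hyperbolic, then it is virtually special.
\end{theorem}

\begin{proof}
By Section \ref{tori} we may pass to a $\phi$-invariant finite index subgroup and assume that $H$ is torsion-free. We induct on the rank of $H$, noting that free factors of $H$ are hyperbolic. The surjective case is Lemma \ref{auto}. The case where some $\phi^m(H)$ lies in a proper free factor, and the case $\lambda=1$, follow from the inductive hypothesis exactly as in Theorem \ref{main}.

In the remaining case, Proposition \ref{qc}, Lemma \ref{stab} and induction show that the $P_i$ form a malnormal family of quasiconvex, virtually special subgroups. In particular they are residually finite. So we can choose the $P_i^\circ$ in \eqref{kernels} to make the filling long enough for Lemma \ref{filling} and Theorem \ref{ascent}. By Lemma \ref{quotient}, the hyperbolic group $\overline G$ is $\overline H*_{\overline\phi}$ with $\overline H$ finitely generated and virtually free.

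Choose a free subgroup $F'\leq\overline H$ of finite index with $\overline\phi(F')\leq F'$. The ranks of the free groups $\overline\phi^{\,k}(F')$ are eventually constant. Since free groups of finite rank are Hopfian, $\overline\phi$ is injective on $A=\overline\phi^{\,k}(F')$ for large $k$. By Section \ref{tori}, $A*_{\overline\phi}$ has finite index in $\overline G$. It is virtually special by Theorem \ref{main}, so $G$ is virtually special by Theorem \ref{ascent}.
\end{proof}

\begin{remark}
We have not treated hyperbolic groups $H$ which fail to be virtually torsion-free. The conclusion cannot hold for such a group, because a subgroup of a virtually special group is virtually torsion-free.
\end{remark}

\end{document}
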